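\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\wid}{wd}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cN}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\cO}{\mathcal O}
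\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathscr S}
\newcommand{\OO}{\mathbb O}
\newcommand{\EE}{\mathbb E}
\newcommand{\WW}{\mathbb W}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Quasi-polynomial growth of decomposition numbers]
{Modular decomposition numbers of symmetric groups\\ and cyclotomic Hecke algebras:\\ quasi-polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the size of the decomposition numbers of $\mathfrak S_n$ labelled by partitions with at most $h$ columns, in characteristic $p>h$. The super-strong linkage principle of Bowman and Cox bounds them by path counts which grow exponentially with $n$. Our first main result bounds the sum of all of them, over all degrees, by $\exp(C(\log n)^{\lfloor h/2\rfloor+2})$. Next, we show that a quasi-polynomial bound is the best one can have: for three columns there are already decomposition numbers of size $\exp(c(\log n)^2)$. Finally, we extend the upper bound to higher levels and to the $p$-Kazhdan--Lusztig polynomials of affine type $A$.
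\end{abstract}
\maketitle

\section*{Introduction}

Fix $h\geq2$ and a field $\Bbbk$ of characteristic $p>h$. Let $\lambda,\mu$ be partitions of $n$ with at most $h$ columns, and let $S(\lambda)$ and $D(\mu)$ be the graded Specht and simple $\Bbbk\mathfrak S_n$-modules. The super-strong linkage principle of Bowman and Cox \cite[Theorem A]{BC} is the inequality
\begin{equation}\label{BC}\tag{1}
[S(\lambda):D(\mu)\langle k\rangle]\leq
|\{\mathsf s\in \mathrm{Path}^+(\lambda,\mathsf t^\mu)\mid \deg(\mathsf s)=k\}|,
\end{equation}
whose right-hand side counts the dominant foldings of a path $\mathsf t^\mu$ in an alcove geometry. This count can be as large as $2^{n/p}$, up to a polynomial factor (Example \ref{paths}).

Riche--Williamson \cite{RW} and, with the grading and in all levels, Bowman--Cox--Hazi \cite{BCH} identified the regular decomposition numbers with $p$-Kazhdan--Lusztig polynomials. This identification does not say how large they are. For $h=2$ they are $0$ or $1$. For $h=3$ the billiards conjecture of Lusztig and Williamson \cite{LW} predicted exponential growth, which would have made the order of magnitude of \eqref{BC} correct. Jensen \cite{Je} found that this conjecture needs a correction, after which it no longer implies exponential growth. To our knowledge, neither a subexponential upper bound nor a superpolynomial lower bound has been proved for any $h\geq3$. We prove both.

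\begin{thmA}
Let $p>h\geq2$. There is a constant $C=C(p,h)$ such that, for all $n\geq2$,
\begin{equation}\label{main}\tag{2}
\sum_{\lambda,\mu}\ \sum_{k\in\mathbb Z}\,[S(\lambda):D(\mu)\langle k\rangle]
\ \leq\ \exp\big(C(\log n)^{\lfloor h/2\rfloor+2}\big),
\end{equation}
where $\lambda,\mu$ run over the partitions of $n$ with at most $h$ columns. The same bound holds for the dimension of each indecomposable polynomial tilting $\GL_h$-module of degree $n$.
\end{thmA}

The hypotheses are those of \eqref{BC}; in particular $n$ is unrestricted and singular blocks are included. So the right-hand side of \eqref{BC} can always be replaced by its minimum with the right-hand side of \eqref{main}. The gain is asymptotic: we do not compute $C$, and \eqref{main} detects no new zeroes. Our second result shows that no polynomial bound exists.

\begin{thmB}
Let $p>3$. As $n\to\infty$, there are partitions $\lambda,\mu$ of $n$ with at most three columns such that
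\[
[S(\lambda):D(\mu)]\ \geq\ n^{(\frac12-o(1))\log_p n}.
\]
\end{thmB}

Thus for $p>h\geq3$ the logarithm of the largest decomposition number lies between $c(\log n)^2$ and $C(\log n)^{\lfloor h/2\rfloor+2}$ for large $n$. We do not determine the exact power of $\log n$. As with \eqref{BC}, the upper bound has a version in higher levels. We write $H_n(\kappa)$ for the cyclotomic quiver Hecke algebra of level $\ell$, multicharge $\kappa$ and quantum characteristic $e$.

\begin{thmC}
Let $h,\ell\geq1$ and $p>h\ell\geq2$, and put $q(n)=\exp(C(\log n)^{\lfloor h\ell/2\rfloor+2})$ for a suitable $C=C(p,h\ell)$. Let $n\geq 2$.
\begin{itemize}
\item[$(i)$] Let $e=p$ and let $\kappa$ be arbitrary. If each component of the $\ell$-multipartition $\lambda$ of $n$ has at most $h$ columns, then the Specht module $S(\lambda)$ of $H_n(\kappa)$ has length at most $q(n)$.
\item[$(ii)$] The parabolic $p$-Kazhdan--Lusztig polynomials of type $A_{h-1}\times\dots\times A_{h-1}\subseteq\widehat A_{h\ell-1}$ satisfy ${}^pn_{x,y}(1)\leq q(n)$ whenever $y$ has length at most $n$.
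\end{itemize}
\end{thmC}

For $h=1$, part $(ii)$ covers all $p$-Kazhdan--Lusztig polynomials of type $\widehat A_{\ell-1}$. By \cite{BCH}, it also bounds the regular decomposition numbers treated there for every $e>h\ell$.

The proofs use coherent sheaves on the Springer resolution in place of paths. They rest on the functor of Achar--Riche \cite{AR} and on the work of Achar--Hardesty \cite{AH1,AH2}, which is the closest to ours. Achar and Hardesty describe the sheaf attached to a tilting module over the \emph{open} orbit in its support. We estimate such sheaves over \emph{all} nilpotent orbits, working downwards. Each non-zero orbit costs a factor governed by tilting modules in smaller rank. The zero orbit costs a single factor governed by tilting modules for $\GL_h$ itself, with weights divided by $p-h+1$. The number of orbits does not depend on $n$, and the resulting recursion gives \eqref{main}. Several devices are adapted from elsewhere, and we credit them where they appear.

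Sections \ref{s1} and \ref{s2} collect what we need about minimal complexes and coherent sheaves. Section \ref{s3} studies a single orbit. Section \ref{s4} contains the main induction, and Section \ref{s5} the lower bound. In Section \ref{s6} we return to decomposition numbers, deduce the three theorems, and compare \eqref{BC} with \eqref{main} in an example.

\section{Minimal complexes}\label{s1}

Until Section \ref{s6}, the field $\Bbbk$ is algebraically closed of characteristic $p>h\geq2$, and $G=\GL_h$. The letter $C$ denotes a positive constant which may change from one occurrence to the next. It depends only on $p$, $h$ and on auxiliary choices made once and for all. In estimates we assume $n\geq2$.

\begin{defn}
An object $X$ of a triangulated category is {\sf built from} $X_1,\dots,X_s$ if it is a direct summand of an iterated extension with these factors, counted with repetition.
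\end{defn}

In this case $\dim\Phi(X)\leq\sum_i\dim\Phi(X_i)$ for every cohomological functor $\Phi$.

Let $\cS$ be a Hom-finite Krull--Schmidt category. Each $X\in K^b(\cS)$ is represented by a {\sf minimal complex} $X^\bullet$, meaning one whose differentials lie in the radical. It is unique up to isomorphism and is a summand of every complex representing $X$. The notation $X^i$ always refers to a term of the minimal complex, and $X^{>i}\to X\to X^{\leq i}$ is the triangle of its stupid truncations. For indecomposable $E\in\cS$, apply $\Hom(E,-)/\mathrm{rad}$ termwise and take cohomology. This gives a cohomological functor $m_E^\bullet$, and $\dim m^i_E(X)$ is the multiplicity of $E$ in $X^i$.

Let $F$ be a product of general linear groups of total rank at most $h$. Then $D^b(\Rep F)\simeq K^b(\mathrm{Tilt}\,F)$, so every $F$-module $M$ has a minimal tilting complex $M^\bullet$; see \cite{Gr}.

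\begin{defn}
The {\sf width} of a weight is $\wid(\lambda)=\sum_{\alpha>0}|\langle\lambda,\alpha^\vee\rangle|$. The width of a module is the largest width of its weights. We set
\[
\|M\|=\sum_i\dim M^i,\qquad
g_F(n)=\sup\{\|M\|/\dim M\mid M\neq0,\ \wid(M)\leq n\},\qquad g_m=g_{\GL_m}.
\]
\end{defn}

The supremum can be taken over simple modules. Hence it is finite, $g_1=1$, and $g_{F\times F'}\leq g_Fg_{F'}$. Every root of $G$ has width $2(h-1)$.

\begin{lem}\label{amp}
We have $M^i=0$ for $|i|>\wid(M)/p+C$.
\end{lem}

\begin{proof}
We may assume that $M=L(\lambda)$. By \cite[II.6.20]{Ja}, the groups $\Ext^i(\Delta(\mu),M)$ and $\Ext^i(M,\nabla(\mu))$ vanish for $i>\sum_{\alpha>0}\langle\lambda+\rho,\alpha^\vee\rangle/p$. If $M^i$ is the last non-zero term, then $\Ext^i(M^i,M)\neq0$ by minimality. The first non-zero term is treated dually.
\end{proof}

\begin{lem}\label{coh}
Fix a connected algebraic group $K$, a Borel subgroup $T_K\ltimes U_K$, and a linear form $\xi$ on the weights of $T_K$ which is positive on the weights of $\mathrm{Lie}\,U_K$. If $\xi\leq n$ on the weights of a $K$-module $M$, then $H^i(K,M)=0$ for $i>Cn$, and
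\[
\dim H^\bullet(K,M)\leq\exp(C\log^2n)\dim M.
\]
\end{lem}

\begin{proof}
By Kempf vanishing we may replace $K$ by its Borel subgroup, and then assume that $M$ is a character. Choose a $T_K$-stable central series of $U_K$ with quotients $\mathbb G_a$. The Lyndon--Hochschild--Serre spectral sequences bound $H^\bullet(K,M)$ by one weight space of a tensor product of algebras $H^\bullet(\mathbb G_a,\Bbbk)$. If $\mathbb G_a$ has weight $\alpha$, then by \cite[I.4.27]{Ja}
\begin{equation}\label{Ga}
H^\bullet(\mathbb G_a,\Bbbk)=\Lambda(y_0,y_1,\dots)\otimes\Bbbk[z_1,z_2,\dots],
\end{equation}
where $y_r$ and $z_r$ have degrees $1$ and $2$, and both have weight $-p^r\alpha$. At most $C\log n$ generators can occur in the relevant weight space, and the sum of their exponents is at most $Cn$.
\end{proof}

\begin{cor}\label{weyl}
We have $g_h(n)\leq\exp(C\log^2n)\max\{\|\Delta(\lambda)\|\mid\wid(\lambda)\leq n\}$.
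\end{cor}

\begin{proof}
The module $L(\mu)$ is built from the $\Delta(\lambda)[i]$ with $\lambda\leq\mu$, each taken $\dim\Ext^i(L(\mu),\nabla(\lambda))$ times. If $\wid(\mu)\leq n$, there are at most $n^C$ such $\lambda$, and they satisfy $\wid(\lambda)\leq n$ and $\dim\nabla(\lambda)\leq n^C$. Now apply Lemma \ref{coh}.
\end{proof}

\section{Coherent sheaves on the Springer resolution}\label{s2}

This section states the results that we import and draws some first consequences.

Let $\bG=G\times\Gm$ act on $\g=\mathfrak{gl}_h$, with $\Gm$ acting by weight $-2$. Let $\pi:\tN\to\cN\subset\g$ be the Springer resolution, and put $\cD=D^b\Coh^{\bG}(\tN)$. We write $\{1\}$ for the shift which raises $\Gm$-weights by one and lowers cohomological degrees by one; this is $[1]\langle-1\rangle$ in \cite{AH2}. It preserves the {\sf total degree}, which is the sum of the two.

All functors on sheaves are derived. Put $\cH(X,Y)=\pi_*\mathcal Hom(X,Y)$, viewed on $\cN$ or on $\g$. Every $R\in D^b\Coh^{\bG}(\g)$ is perfect. We write $R^\vee$ for its dual, $R_x$ for its derived fibre at $x\in\g$, and $R\otimes X$ for $\pi^*R\otimes X$. Thus
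\[
\cH(X,R\otimes Y)=R\otimes\cH(X,Y)=\cH(R^\vee\otimes X,Y).
\]
The {\sf support} of $X\in\cD$ will mean the image in $\cN$ of its usual support. For a $\bG$-stable open set $U\subseteq\g$, we write $\Hom_U$ for morphisms in $D^b\Coh^{\bG}(\pi^{-1}U)$. This category is the Verdier quotient of $\cD$ by the objects supported outside $U$, and likewise on $\cN$ \cite[\S2]{AB}.

\subsection{Background}
Let $W_f=\mathfrak S_h$ and let $W$ be the extended affine Weyl group. For a weight $\lambda$, let $w_\lambda$ be the shortest element of $W_ft_\lambda$ and let $l(\lambda)$ be its length. Then
\begin{equation}\label{len}
|l(\lambda)-\wid(\lambda)|\leq C,\qquad |\wid(w_\lambda\cdot0)-p\,l(\lambda)|\leq C,
\end{equation}
where the dot action is dilated by $p$.

\begin{thm}[\cite{BR}, \cite{MR}; see also {\cite[\S3]{AHR}}]\label{braid}
The braid group of $W$ acts weakly on $\cD$ on the right. The action is generated by tensor products with the line bundles $\cO(\lambda)$ and by functors $\sT_s$, for simple $s\in W_f$, whose kernels are sheaves on $\tN\times_{\cN}\tN$. Put $\nabla_\lambda=\cO\cdot\sT_{w_\lambda}$ and $\Delta_\lambda=\cO\cdot(\sT_{w_\lambda^{-1}})^{-1}$.
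\begin{itemize}
\item[$(i)$] We have $\cO\cdot\sT_s=\cO\{-1\}[1]$ for simple $s\in W_f$. For each simple $s\in W$ there is a triangulated functor $\Psi_s$ with triangles
\[
\Psi_sX\to X\cdot\sT_s\to X\{-1\}[1],\qquad X\{1\}[-1]\to X\cdot\sT_s^{-1}\to\Psi_sX.
\]
\item[$(ii)$] The $\nabla_\lambda\{k\}$, ordered by $l(\lambda)$, form a full exceptional collection, with dual collection $\Delta_\lambda\{k\}$. In particular $\Hom(\Delta_\lambda,\nabla_\mu\{k\}[i])$ is $\Bbbk$ if $\lambda=\mu$ and $k=i=0$, and is zero otherwise.
\item[$(iii)$] Each of $\nabla_\lambda,\Delta_\lambda$ has the form $(\cO(\lambda')\cdot b)\{k\}[i]$, where $\lambda'\in W_f\lambda$ and $(b,k,i)$ lies in a fixed finite set.
\end{itemize}
\end{thm}

For $s\in W_f$, the triangles come from the two components of the support of the kernel. The affine simple reflection is conjugate to a finite one under an element of length zero. By the form of the generators and Grothendieck duality, every braid $b$ commutes with tensoring by $G$-modules and satisfies
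\begin{equation}\label{linear}
\cH(X\cdot b,Y\cdot b)\cong\cH(X,Y).
\end{equation}
By $(ii)$, every $X$ is built from the $\nabla_\lambda\{k\}[-i]$, each taken $\dim\Hom(\Delta_\lambda\{k\},X[i])$ times. Dually, it is built from the $\Delta_\lambda\{k\}[i]$, each taken $\dim\Hom(X,\nabla_\lambda\{k\}[i])$ times.

Let $\cD^{\leq0}$ consist of the objects built from $\nabla_\lambda\{k\}[i]$ with $i\geq0$, and $\cD^{\geq0}$ of those built from $\Delta_\lambda\{k\}[i]$ with $i\leq0$. Put $\cS=\cD^{\leq0}\cap\cD^{\geq0}$.

\begin{thm}[\cite{AR}, \cite{AHR}, \cite{AH1}]\label{AR}
The category $\cS$ generates $\cD$. Its objects are built from the $\nabla_\lambda\{k\}$, and also from the $\Delta_\lambda\{k\}$. Its indecomposable objects are the $E_\lambda\{k\}$, where $E_\lambda\cong\nabla_\lambda$ modulo the $\nabla_\mu\{k\}$ with $l(\mu)<l(\lambda)$. There is a triangulated functor $\Xi:\cD\to D^b(\Rep G)$ with $\Xi\circ\{1\}\cong\Xi$ and
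\[
\textstyle\bigoplus_k\Hom(X,Y\{k\})\cong\Hom(\Xi X,\Xi Y).
\]
It sends $\Delta_\lambda,\nabla_\lambda,E_\lambda$ to $\Delta(w_\lambda\cdot0),\nabla(w_\lambda\cdot0),T(w_\lambda\cdot0)$, and $\cO\otimes M$ to the Frobenius twist $M^{[1]}$.
\end{thm}

Since $\Hom(\cS,\cS[i])=0$ for $i\neq0$, we have $\cD\simeq K^b(\cS)$. The notation of Section \ref{s1} therefore applies. The classes $\cD^{\leq0}$ and $\cD^{\geq0}$ consist of the minimal complexes in non-positive and non-negative degrees.

Let $x\in\cN$ have $m_i$ Jordan blocks of size $i$. Its stabiliser is $\bG_x=\bF\ltimes\bG_x^{\rm u}$, where $\bG_x^{\rm u}$ is unipotent, $\bF=F\times\Gm$ and $F=\prod_i\GL_{m_i}$. This $\Gm$ is embedded by $z\mapsto(\phi(z),z)$ for a cocharacter $\phi$ associated to $x$. It has positive weights on $\mathrm{Lie}\,\bG_x^{\rm u}$, and weights at most $-2$ on the normal space $N=\g/[\g,x]$ \cite[Lemma 4.1]{AH2}. In particular, Lemma \ref{coh} applies to $\bG_x$. Restricting a weight from $G$ to $F$ sums its coordinates over each Jordan block, so restriction does not increase width.

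\begin{thm}[\cite{AH1}, {\cite[Lemma 2.1 and \S\S5--7]{AH2}}]\label{AH}
There is a bounded co-$t$-structure on $D^b\Coh^{\bG}(\cN)$ whose coheart $\cS_{\cN}$ contains $\pi_*\cS$. The indecomposable objects of $\cS_\cN$ are the $\sS(\OO,T)\{k\}$, where $\OO=Gx$ is an orbit and $T$ is an indecomposable tilting $F$-module. The object $\sS(\OO,T)$ has support $\overline\OO$. Away from $\overline\OO\setminus\OO$, it is the direct image of the vector bundle on $\OO$ with fibre $T$, on which $\Gm$ and $\bG_x^{\rm u}$ act trivially. Moreover,
\begin{equation}\label{van}
H^i(\bG_x,T\{k\})=0\qquad\text{for all } i>0,\ k\in\mathbb Z.
\end{equation}
\end{thm}

\subsection{First consequences}

\begin{defn}
Let $\cW_n\subset\cD$ be the thick subcategory generated by the $\nabla_\lambda\{k\}$ with $l(\lambda)+|k|\leq n$. An object $X$ has {\sf range} $n$ if $X\in\cW_n$, if $X^i=0$ for $|i|>n$, and if the centre of $G$ acts on $X$ by a single character.
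\end{defn}

For a given central character there are at most $n^C$ such pairs $(\lambda,k)$.

\begin{lem}\label{range}
\begin{itemize}
\item[$(i)$] The functor $\sT_s$ preserves $\cD^{\leq0}$, and $\sT_s^{-1}$ preserves $\cD^{\geq0}$. Both map $\cW_n$ into $\cW_{n+1}$. Elements of length zero preserve all these classes.
\item[$(ii)$] The category $\cW_n$ is also generated by the $\Delta_\lambda\{k\}$, or by the $E_\lambda\{k\}$, with $l(\lambda)+|k|\leq n$. The objects $\Delta_\lambda$ and $\nabla_\lambda$ have range $l(\lambda)$. Terms and stupid truncations of an object of range $n$ have range $n$.
\item[$(iii)$] If $X=\Delta_\mu$ and $j\geq-1$, then $X^{>j}[j+1]$ is built from objects $\Delta_\lambda\{k\}$ with $l(\lambda)\leq l(\mu)$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ Elements of length zero permute the $\nabla_\lambda$ and the $\Delta_\lambda$, preserving $l$. If $w_\lambda s>w_\lambda$, then $\nabla_\lambda\cdot\sT_s$ is either $\nabla_\lambda\{-1\}[1]$ or $\nabla_{\lambda'}$ with $w_{\lambda'}=w_\lambda s$. If $w_\lambda s<w_\lambda$, then $\nabla_\lambda\cdot\sT_s^{-1}=\nabla_{\lambda'}$ with $w_{\lambda'}=w_\lambda s$. The analogous statements hold for $\Delta_\lambda$, with $\sT_s$ and the shift inverted. The claims follow, because $X\cdot\sT_s$ is built from $X\cdot\sT_s^{-1},X\{1\},X\{-1\}[1]$, while $X\cdot\sT_s^{-1}$ is built from $X\cdot\sT_s,X\{-1\},X\{1\}[-1]$.

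$(ii)$ By $(i)$ and the two triangles, $\Psi_s$ preserves $\cS$ and maps $\cW_n$ into $\cW_{n+1}$. If $w_{\lambda'}=w_\lambda s>w_\lambda$, then $E_{\lambda'}$ is a summand of $\Psi_sE_\lambda$, as one sees from the factor of greatest length. By induction $\Delta_\lambda,E_\lambda\in\cW_{l(\lambda)}$. The generation statements follow by unitriangularity, and they imply the last claim. The triangles also show that $\sT_s^{\pm1}$ extends the degrees of a minimal complex by at most one. This gives the range of $\Delta_\lambda$ and $\nabla_\lambda$.

$(iii)$ We have $\Hom(\cS,\nabla_\lambda\{k\}[i])=0$ for $i\neq0$. So the complex $\Hom(X^\bullet,\nabla_\lambda\{k\})$ computes $\Hom^\bullet(X,\nabla_\lambda\{k\})$, and it is exact except at $X^0$. Its truncation to the terms $X^i$ with $i>j$ is then exact except at $X^{j+1}$. Hence $\Hom(X^{>j}[j+1],\nabla_\lambda\{k\}[i])=0$ for $i\neq0$. The bound on $l(\lambda)$ comes from $(ii)$.
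\end{proof}

\begin{prop}\label{pure}
If $E,E'\in\cS$, then $\cH(E,E')\in\cS_\cN$.
\end{prop}

\begin{proof}
By \eqref{linear}, we have $\cH(\Delta_\lambda,E')=\pi_*(E'\cdot\sT_{w_\lambda^{-1}})$ and $\cH(\nabla_\lambda,E')=\pi_*(E'\cdot\sT_{w_\lambda}^{-1})$. By Lemma \ref{range}, these lie in $\pi_*\cD^{\leq0}$ and $\pi_*\cD^{\geq0}$ respectively. As $E$ is built from the $\Delta_\lambda\{k\}$ and also from the $\nabla_\lambda\{k\}$, the object $\cH(E,E')$ lies in both halves of the co-$t$-structure.
\end{proof}

The next argument is standard in the localisation of weight structures \cite[\S8.1]{Bo}.

\begin{lem}\label{lift}
Let $Z\subseteq\cN$ be closed and $G$-stable, and let $\sS\in\cS_\cN$. Let $A\in D^b\Coh^{\bG}(\cN)$ satisfy $\Hom(A,\sS'[i])=0$ for all $i>0$ and all $\sS'\in\cS_\cN$ supported on $Z$. Then each morphism $A\to\sS$ over $\cN\setminus Z$ extends to $\cN$.
\end{lem}

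\begin{proof}
Represent the morphism by $A\to R\leftarrow\sS$, where $\sS\to R$ has cone $Y$ supported on $Z$. By Theorem \ref{AH} and induction on orbits, the objects $\sS'$ generate all objects supported on $Z$. They have no positive extensions. So there is a triangle $Y'\to Y\to Y''$ with $Y'$ built from objects $\sS'[i]$ with $i\leq0$, and $Y''$ built from those with $i>0$. The map $Y\to\sS[1]$ vanishes on $Y'$, so it factors through $Y''$. We may thus replace $R$ so that $Y=Y''$. Then $\Hom(A,Y)=0$, and $A\to R$ lifts to $\sS$.
\end{proof}

\begin{lem}\label{gen}
There is $P\in\cS$ with the following property. If $l(\lambda)\leq n$, then $\Delta_\lambda$ and $\nabla_\lambda$ are built from at most $C$ objects $P\otimes M\{k\}[i]$, where $|k|,|i|\leq C$ and $M$ is a $G$-module with $\wid(M)\leq Cn$ and $\dim M\leq n^C$.
\end{lem}

\begin{proof}
Up to a power of $\det$, the bundle $\cO(\lambda')$ is a tensor product of $h-1$ bundles $\cO(m)$ with $|m|\leq Cn$, pulled back from the Pl\"ucker projective spaces. For $m\geq0$, Beilinson's resolution builds $\cO(m)$ equivariantly from the objects $\Omega^i(i)\otimes H^0(\cO(m-i))[i]$. For $m<0$ we dualise it. By Theorem \ref{braid}$(iii)$, the statement therefore holds with a finite list of objects in place of $P$. Let $P$ be the sum of all terms of their minimal complexes.
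\end{proof}

\begin{defn}
Fix such a $P$. The {\sf size} of $X\in\cD$ at $x\in\cN$ is $|X|_x=\dim H^\bullet(\cH(P,X)_x)$.
\end{defn}

The size is constant on orbits, invariant under shifts, and subadditive in triangles. By Lemma \ref{gen}, for any fixed $A\in\cD$ we have
\begin{equation}\label{fixed}
\dim H^\bullet(\cH(A,X)_x)\leq C_A|X|_x .
\end{equation}
Taking $A=X$ shows that $|X|_x=0$ only if $x$ lies outside the support of $X$.

\section{One orbit at a time}\label{s3}

In this section we fix a closed $G$-stable set $Z\subseteq\cN$ and an orbit $\OO=Gx$ which is open in $Z$. We put $U=\g\setminus Z$ and $U'=U\cup\OO$, and write $\cS_Z$ for the objects of $\cS$ supported on $Z$. Our goal is Proposition \ref{key}, which bounds the size at $x$ of the terms of a minimal complex.

\subsection{Restriction to a slice}
Choose an $\bF$-stable complement $\mathfrak v$ to $[\g,x]$ in $\g$. One exists because $\g$ is a sum of spaces $\Hom(\Bbbk^i,\Bbbk^j)\otimes\Hom(\Bbbk^{m_i},\Bbbk^{m_j})$, where $x$ and $\Gm$ act on the first factor and $F$ on the second. The slice $\Sigma=x+\mathfrak v$ is contracted to $x$ by $\Gm\subset\bF$. Hence $G\times\Sigma\to\g$ is smooth and $\Sigma\cap Z$ is the reduced point $x$. In particular, restriction to $\Sigma$ is exact on equivariant sheaves.

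\begin{defn}
Let $\EE^t(X,Y)$ be the part of total degree $t$ in the $\bF$-module $\Ext^\bullet_{\tN}(X,Y)\otimes_{\Bbbk[\g]}\Bbbk[\Sigma]$. Here $\Ext$ is non-equivariant, and weights are taken for $\Gm\subset\bF$.
\end{defn}

This is cohomological in each variable and inherits the Yoneda product. Its role resembles that of the Brauer construction for permutation modules.

\begin{lem}\label{brauer}
Let $E,E'\in\cS$, with at least one of them in $\cS_Z$. Then $\EE^t(E,E')=0$ for $t\neq0$, the $\bF$-module $\EE^0(E,E')$ is tilting, and the map $\Hom(E,E')\to\EE^0(E,E')^{\bF}$ is surjective.
\end{lem}

\begin{proof}
By Proposition \ref{pure} and Theorem \ref{AH}, the restriction of $\cH(E,E')$ to $U'$ is a sum of shifted bundles $T\{k\}$ on $\OO$. This gives the first two claims. An $\bF$-invariant vector lies in the summands with $k=0$, so it defines a morphism $\cO_\cN\to\cH(E,E')$ over $\cN\cap U'$. As $\cO_\cN=\pi_*\cO\in\cS_\cN$, this morphism extends to $\cN$ by Lemma \ref{lift}.
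\end{proof}

\begin{lem}\label{modules}
Let $\WW\in\cS_Z$ and $B=\EE^0(\WW,\WW)$. Let $\mathcal M$ be the category of $\bF$-equivariant right $B$-modules. Let $\mathcal P\subset\mathcal M$ consist of the summands of the modules $T\otimes B$, with $T$ a tilting $\bF$-module. Then $K^b(\mathcal P)\to D^b(\mathcal M)$ is fully faithful. If each $Y^i$ is a summand of $\WW$, then $\EE^0(\WW,Y^\bullet)$ is a minimal complex over $\mathcal P$, and its cohomology in degree $t$ is $\EE^t(\WW,Y)$.
\end{lem}

\begin{proof}
We have $\Ext^i_{\mathcal M}(T\otimes B,T'\otimes B)=\Ext^i_{\bF}(T,T'\otimes B)$. This vanishes for $i>0$ because $B$ is tilting, which proves the first claim. For summands $E,E'$ of $\WW$ we have
\[
\Hom_{\mathcal M}(\EE^0(\WW,E),\EE^0(\WW,E'))=\EE^0(E,E')^{\bF}.
\]
So $\EE^0(\WW,-)$ is full on such objects, by Lemma \ref{brauer}. A full additive functor preserves radical morphisms, and this gives minimality. The cohomology is as stated because $\EE^t(\WW,Y^i)=0$ for $t\neq0$.
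\end{proof}

\begin{cor}\label{supp}
The support of any $Y\in\cD$ is the union of the supports of the $Y^i$.
\end{cor}

\begin{proof}
Apply the lemma with $Z$ equal to this union, $\OO$ any orbit open in it, and $\WW=\bigoplus Y^i$. The minimal complex $\EE^0(\WW,Y^\bullet)$ is non-zero, so it is not acyclic. Thus $\EE^\bullet(\WW,Y)\neq0$, and $\OO$ lies in the support of $Y$. The union of such orbits is dense in $Z$.
\end{proof}

Let $P_Z\in\cS_Z$ be the sum of the terms of $\cO_Z^\vee\otimes P$. Since $\cO_Z|_\Sigma=\Bbbk_x$, we have $|E|_x=\dim\EE^\bullet(\cO_Z^\vee\otimes P,E)$. This gives the first inequality in
\begin{equation}\label{compare}
|E|_x\leq\dim\EE^0(P_Z,E)\leq C|E|_x\qquad(E\in\cS).
\end{equation}
The second follows from \eqref{fixed}, since $\cH(P_Z,E)|_{U'}$ is a sum of shifted bundles on $\OO$ of total rank $\dim\EE^0(P_Z,E)$.

\begin{defn}
Let $\sigma^i=\bigoplus_E(m_E^i)^{\oplus|E|_x}$, where $E$ runs over the indecomposable objects of $\cS_Z$.
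\end{defn}

This is a cohomological functor on $\cD$. By Corollary \ref{supp}, we have $\dim\sigma^i(Y)=|Y^i|_x$ whenever $Y$ is supported on $Z$. In particular $\sigma^i$ kills the objects supported on $Z\setminus\OO$, so it factors through restriction to $U'$.

\begin{prop}\label{tensor}
Fix $E\in\cS_Z$. Let $M$ be a $G$-module, and regard its $\phi$-weight spaces $M_d$ as $F$-modules. Then
\[
\dim\sigma^i(E\otimes M)\leq C_E\sum_d\dim\,(M_d)^{i-d}.
\]
In particular $\dim\sigma^\bullet(E\otimes M)\leq C_E\,g_F(\wid M)\dim M$.
\end{prop}

\begin{proof}
Put $Y=E\otimes M$ and $\WW=E\oplus P_Z\oplus\bigoplus Y^i$. By Lemma \ref{modules}, the minimal complex $\EE^0(\WW,Y^\bullet)$ has cohomology $M_d\otimes\EE^0(\WW,E)$ in degree $d$. So it is built from the complexes $(M_d)^\bullet\otimes\EE^0(\WW,E)[-d]$ in $D^b(\mathcal M)$, and therefore in $K^b(\mathcal P)$. By minimality, $\EE^0(\WW,Y^i)$ is a summand of $\bigoplus_d(M_d)^{i-d}\otimes\EE^0(\WW,E)$. Multiply by the idempotent of $B$ belonging to $P_Z$, and use \eqref{compare}.
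\end{proof}

\subsection{Infinitesimal neighbourhoods}
Let $I\subset\cO_\g$ be the ideal of $Z$, and set
\[
J_m=I^m/I^{m+1},\qquad Q_a=\cO_\g/I^a,\qquad K_a=Q_a^\vee,\qquad
L_a=\mathrm{Cone}(K_a\to\cO_\g\to Q_a).
\]
The object $L_a$ is a finite form of the Tate construction \cite{Gre}. Note that $Q_a$ is built from the $J_m$ with $m<a$, and $K_a$ from their duals. Over $U'$, the sheaf $J_m$ is the bundle on $\OO$ with fibre $\Sym^mN^*$. Likewise $J_m^\vee[\dim N]$ is the bundle with fibre
\[
V_m=(\Sym^mN^*)^*\otimes\det N.
\]
We shall use Deligne's formula
\begin{equation}\label{deligne}
\varinjlim_a\Hom(I^a\otimes X,Y)=\Hom_U(X,Y),
\end{equation}
and its analogue with $\Hom_{U'}$ on the left. These hold equivariantly because rational cohomology commutes with direct limits.

\begin{lem}\label{conn}
Put $\epsilon=2(1-\frac{h-1}p)>0$. For all $E\in\cS$, $m\geq0$ and $i>C-\epsilon m$ we have
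\[
\sigma^i(J_m^\vee\otimes E)=0=\sigma^{-i}(J_m\otimes E),
\]
where $C$ does not depend on $E$.
\end{lem}

\begin{proof}
Let $E'\in\cS_Z$. We first show that
\begin{equation}\label{two}
\Hom_{U'}(E',J_m^\vee\otimes E[i])=0=\Hom_{U'}(J_m\otimes E,E'[i])\qquad\text{for }i>C-\epsilon m.
\end{equation}
Each of these is the $i$th equivariant cohomology over $U'$ of $J_m^\vee\otimes\sS$, for some $\sS\in\cS_\cN$ supported on $Z$. Over $U'$, this complex is built from shifted bundles on $\OO$ with fibres
\[
T\{k\}\otimes V_m\otimes\Lambda^jN^*[j-\dim N],
\]
where $T$ is tilting; the exterior powers are the Tor sheaves of $\cO_\OO$ with itself. The module $V_m\otimes\Lambda^jN^*$ has $\Gm$-weights $d\leq-2m$ and $F$-width at most $2(h-1)m+C$. Filter it by $\Gm$-weight and apply Lemma \ref{amp}. This builds it from objects $T'\{d\}[-d-r]$ with $T'$ tilting and $r\leq2(h-1)m/p+C$. As $d+r\leq C-\epsilon m$ and $T\otimes T'$ is tilting, \eqref{two} follows from \eqref{van}.

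Now let $Y=J_m^\vee\otimes E$, and let $i$ be maximal with $\sigma^i(Y)\neq0$. Then $Y\cong Y^{\leq i}$ over $U'$. The map $Y^i[-i]\to Y^{\leq i}$ is non-zero over $U'$, since $\sigma^i$ does not kill it. So $i\leq C-\epsilon m$ by \eqref{two}. For $Y=J_m\otimes E$, argue in the same way with $Y^{\geq i}\to Y^i[-i]$ and $i$ minimal.
\end{proof}

Call a cohomological functor $\Phi^\bullet$ on $\cD$ {\sf convergent} if, for each $Y$ and $i$, both $\Phi^i(J_m\otimes Y)$ and $\Phi^i(J_m^\vee\otimes Y)$ vanish for $m\gg0$. Lemma \ref{conn} shows that $\sigma^\bullet$ is convergent.

\begin{lem}\label{tate}
Let $\Phi^\bullet$ be convergent, and let $Y\to Y'\to Y''$ be morphisms whose composite is an isomorphism over $U$. For each $i$ and all $a\gg0$, we have $\dim\Phi^i(L_a\otimes Y)\leq\dim\Phi^i(L_a\otimes Y')$.
\end{lem}

\begin{proof}
The cone $X$ of the composite is supported on $Z$. It suffices to show that $\Phi^j(L_a\otimes X)=0$ for each fixed $j$ and $a\gg0$. By \eqref{deligne}, the systems $(I^a\otimes X)_a$ and $((I^a)^\vee\otimes X)_a$ are essentially zero: given $a$, the transition map between the terms $a$ and $a'$ vanishes for $a'\gg a$. By convergence, the transition maps become isomorphisms under $\Phi^j$ once $a$ is large. So $\Phi^j$ kills both systems for $a\gg0$. Finally, $L_a$ is built from $(I^a)^\vee$ and $I^a[1]$.
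\end{proof}

\begin{prop}\label{key}
For all $a\gg0$, all $X\in\cD$ and all $i$, we have
\[
|X^i|_x\leq C\sum_{j\in\{i-1,i\}}\Big(\dim\sigma^j(K_a\otimes X)+\dim\sigma^j(L_a\otimes X^{>j})\Big),
\]
where $C$ does not depend on $a$.
\end{prop}

\begin{proof}
By \eqref{deligne}, the map $I^a\otimes P_Z\to P_Z$ is zero for $a\gg0$. Then $P_Z$ is a summand of $Q_a\otimes P_Z$. So for $E\in\cS$, the space $\EE^0(P_Z,E)$ is a summand of $\EE^0(P_Z,K_a\otimes E)$. By Lemma \ref{brauer}, the latter is a subquotient of $\EE^0(P_Z,(K_a\otimes E)^0)$. Hence \eqref{compare} gives $|E|_x\leq C\dim\sigma^0(K_a\otimes E)$. Taking $E=X^i$ and using the triangle $X^i[-i]\to X^{\leq i}\to X^{\leq i-1}$, we obtain
\[
|X^i|_x\leq C\sum_{j\in\{i-1,i\}}\dim\sigma^j(K_a\otimes X^{\leq j}).
\]
Consider the exact sequence
\[
\sigma^j(K_a\otimes X)\to\sigma^j(K_a\otimes X^{\leq j})\xrightarrow{\ \partial\ }\sigma^{j+1}(K_a\otimes X^{>j}).
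\]
The connecting map $\sigma^j(X^{\leq j})\to\sigma^{j+1}(X^{>j})$ is zero, because the differential of $X^\bullet$ is radical. By naturality, the image of $\partial$ maps to zero in $\sigma^{j+1}(X^{>j})$, and hence in $\sigma^{j+1}(Q_a\otimes X^{>j})$. It is therefore contained in the image of $\sigma^j(L_a\otimes X^{>j})$.
\end{proof}

\section{The upper bound}\label{s4}

This section is devoted to the following theorem, from which all our upper bounds will be deduced.

\begin{thm}\label{upper}
We have $g_h(n)\leq\exp(C(\log n)^{\lfloor h/2\rfloor+2})$. The same bound holds for $\dim T(\lambda)$ whenever $\wid(\lambda)\leq n$.
\end{thm}

We argue by induction on $h$. Call a quantity {\sf small} if it is at most $\exp(C(\log n)^{\lfloor h/2\rfloor+1})$. Products of boundedly many small quantities are small, and $\exp(C\log^2n)$ is small. If $x\neq0$, each factor of $F$ has rank at most $\max(1,h-2)$. So by induction
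\begin{equation}\label{ind}
g_F(Cn)\text{ is small for every }x\neq0.
\end{equation}
For $h\leq3$ these groups $F$ are tori, which starts the induction.

\subsection{Models over an open set}
Let $U$ be the complement in $\g$ of a closed $G$-stable subset of $\cN$, possibly empty. Let $Y$ be an object of range $n$ such that $|Y|_x\leq s$ for all $x\in U\cap\cN$. The use of weights in the next proof follows the pattern of \cite{Te}.

\begin{lem}\label{hom}
If $l(\lambda)+|k|\leq n$, then
\[
\sum_i\dim\Hom_U(\Delta_\lambda\{k\},Y[i])\leq s\exp(C\log^2n),
\]
and the terms with $|i|>Cn$ vanish.
\end{lem}

\begin{proof}
We may assume that $\Delta_\lambda$ and $Y$ have the same central character. Put $R=\cH(\Delta_\lambda\{k\},Y)$, which vanishes outside $\cN$. Adjoin the orbits in $U\cap\cN$ to $\g\setminus\cN$ one at a time, in order of decreasing dimension. At each step use \eqref{deligne} and the filtration of $Q_a$ by the $J_m$. This gives
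\[
\dim\Hom_U(\Delta_\lambda\{k\},Y[i])\leq\sum_x\sum_{m\geq0}\dim H^{i-\dim N}(\bG_x,V_m\otimes R_x),
\]
where $x$ runs over representatives of these orbits.

By Lemma \ref{gen}, we have $\dim H^\bullet(R_x)\leq sn^C$. By the same lemma and the range of $Y$, the fibre $R_x$ is built from objects $\cH(P,P)_x\otimes M\{k'\}[i']$ with $\wid(M),|k'|,|i'|\leq Cn$. As $R_x$ has trivial central character, its cohomological degrees and all coordinates of its weights are at most $Cn$ in absolute value.

If $m>Cn$, all $\Gm$-weights of $V_m\otimes H^\bullet(R_x)$ are negative. Those of $H^\bullet(\bG_x^{\rm u},\Bbbk)$ are non-positive, so such terms vanish. Apply Lemma \ref{coh} to the remaining terms.
\end{proof}

\begin{lem}\label{model}
There are morphisms $Y\to Y'\to Y''$ whose composite is an isomorphism over $U$, such that $Y'$ is built from at most $s\exp(C\log^2n)$ objects $\nabla_\lambda\{k\}[i]$ with $l(\lambda)\leq n$ and $|i|\leq Cn$.
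\end{lem}

\begin{proof}
Let $\cW$ be the part of $\cW_n$ with the central character of $Y$. It has a finite full exceptional collection. By Bondal--Kapranov \cite[\S2]{BK}, every contravariant cohomological functor of finite total dimension on such a category is representable. By Lemma \ref{hom}, this applies to $\Hom_U(-,Y)$. We obtain $Y'\in\cW$ and a morphism $v:Y'\to Y$ over $U$ which induces
\[
\Hom(A,Y')\cong\Hom_U(A,Y)\qquad\text{for all }A\in\cW.
\]
Taking for $A$ the shifts of the $\Delta_\lambda\{k\}\in\cW$ and using Lemma \ref{hom}, we see that $Y'$ is built as claimed. Taking $A=Y$ gives $u:Y\to Y'$ with $vu=\mathrm{id}$ over $U$. Now represent $v$ by a diagram $Y'\to Y''\leftarrow Y$ whose second arrow is an isomorphism over $U$.
\end{proof}

\subsection{The non-zero orbits}
From now on $X=\Delta_\mu$ with $l(\mu)\leq n$. Its terms lie in degrees $0,\dots,n$.

\begin{prop}\label{nonzero}
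For $x\neq0$, the sum $\sum_i|X^i|_x$ is small.
\end{prop}

\begin{proof}
List the orbits in order of decreasing dimension, and assume the result for those preceding $\OO=Gx$. Let $Z$ be the union of $\OO$ and the later orbits. We use the notation of Section \ref{s3}.

We claim that $\sigma^j(K_a\otimes D)$ and $\sigma^j(Q_a\otimes D)$ have small dimension, uniformly in $a$, whenever $D\in\{\Delta_\lambda,\nabla_\lambda\}$ with $l(\lambda)\leq n$ and $|j|\leq Cn$. Since $D$ has range $n$, Lemma \ref{conn} shows that only the $J_m$ and $J_m^\vee$ with $m\leq Cn$ contribute.

Choose a finite-dimensional $\bG$-submodule $A\subset I$ which generates $I$. Let $\mathcal K$ be the kernel of the surjection from $A\otimes\cO_\OO$ onto the conormal bundle. Extend each $\Lambda^r\mathcal K$ to an equivariant coherent sheaf $\mathcal K_r$ supported on $Z$. Over $U'$, the Koszul resolution builds $J_m$ from the objects $\mathcal K_r\otimes\Sym^{m-r}A\,[r]$ with $r\leq\dim A$. It builds $J_m^\vee$ from their duals.

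The finitely many objects $\mathcal K_r\otimes P$ and $\mathcal K_r^\vee\otimes P$ are bounded complexes over $\cS_Z$. So by Lemma \ref{gen}, both $J_m\otimes D$ and $J_m^\vee\otimes D$ are built over $U'$ from at most $n^C$ shifts of objects $E\otimes M$. Here $E$ lies in a fixed finite subset of $\cS_Z$, while $\wid(M)\leq Cn$ and $\dim M\leq n^C$. The claim follows from Proposition \ref{tensor} and \eqref{ind}.

The claim bounds the first term in Proposition \ref{key}. For the second, the object $Y=X^{>j}$ has range $n$, and it has small size at every point of $U\cap\cN$ by our assumption. Take $Y'$ from Lemma \ref{model}. For $a\gg0$, Lemma \ref{tate} gives
\[
\dim\sigma^j(L_a\otimes Y)\leq\dim\sigma^j(L_a\otimes Y')\leq\dim\sigma^j(Q_a\otimes Y')+\dim\sigma^{j+1}(K_a\otimes Y').
\]
The right-hand side is small, by the claim and the way $Y'$ is built.
\end{proof}

\subsection{The zero orbit}
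Here $F=G$, so \eqref{ind} is unavailable and we must track widths precisely. We take $Z=\{0\}$, so that $\Sigma=\g$, and regard each $\EE^t(-,-)$ as a $G$-module.

\begin{lem}\label{diag}
There is $A\in\cD$ such that, for all $Y$ supported on $\{0\}$ and all $j$,
\[
\dim\sigma^j(Y)\leq C\sum_{|r+t-j|\leq C}\dim\big(\EE^t(A,Y)\big)^r .
\]
\end{lem}

\begin{proof}
Let $\mathcal B$ be the flag variety, and let $\Gamma_i\subseteq\mathcal B\times\mathcal B$ be the locus of pairs of flags which agree up to dimension $i$. Then $\Gamma_{i+1}$ is cut out in $\Gamma_i$ by a regular section of $(\mathcal V_{i+1}/\mathcal V_i)^*\boxtimes(\cO^h/\mathcal V_{i+1})$, where the $\mathcal V_i$ are the tautological bundles. As in Kapranov's resolution, the Koszul complexes build the diagonal equivariantly from finitely many objects $A_u^\vee\boxtimes B_u$. Hence every equivariant complex $R$ on $\mathcal B$ is built from the $B_u\otimes\Ext^q_{\mathcal B}(A_u,R)[-q]$.

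View $Y$ as a complex of graded modules over a sheaf of symmetric algebras on $\mathcal B$. Its cohomology lives in finitely many $\Gm$-weights. Filtering by weight therefore builds $Y$ from its weight components $Y_d$, placed on the zero section. Pull each $A_u$ back to $\tN$, and push each $B_u$ forward along the zero section. Since $\Ext^q_{\mathcal B}(A_u,Y_d)=\Ext^q_{\tN}(A_u,Y)_d$, we find that $Y$ is built from the objects
\[
B_u\otimes M_{u,q,d}\{d\}[-q-d],
\]
where $M_{u,q,d}$ is the $G$-module $\Ext^q_{\tN}(A_u,Y)_d$. Put $A=\bigoplus A_u$, and apply Proposition \ref{tensor}, with $\phi$ trivial, to the terms of the $B_u$.
\end{proof}

\begin{prop}\label{zero}
The sum $\sum_i|X^i|_0$ is at most a small multiple of $g_h(n')$, where $n'=\frac{pn}{p-h+1}+C$.
\end{prop}

\begin{proof}
For every $Y\in\cD$ we have
\[
\EE^\bullet(A,J_m\otimes Y)=\Sym^m\g^*\otimes H^\bullet(\cH(A,Y)_0),
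\]
with $\Sym^m\g^*$ in total degree $2m$. For $J_m^\vee$, the first factor is replaced by $V_m$, in a total degree within $C$ of $-2m$. In particular $\EE^\bullet(A,-)$ is convergent.

Let $D\in\{\Delta_\lambda,\nabla_\lambda\}$ with $l(\lambda)\leq n$. By Theorem \ref{braid}$(iii)$ and \eqref{linear}, the fibre $\cH(A,D)_0$ has the form $R\Gamma(\tN,A'\otimes\cO(\lambda'))$. Here $\lambda'\in W_f\lambda$, and $A'$ belongs to a fixed finite set of objects supported on $\{0\}$. So the fibre is built from boundedly many bounded shifts of complexes $R\Gamma(\mathcal B,\cO(\eta))$ with $\wid(\eta)\leq n+C$. By strong linkage \cite[II.6.13]{Ja}, its cohomology has width at most $n+C$. It lies in bounded total degrees, and has dimension at most $n^C$ by Lemma \ref{gen}. Since $\wid(\g)=2(h-1)$, we obtain the following for $R\in\{K_a,L_a\}$, uniformly in $a$:
\begin{itemize}
\item[(a)] $\EE^t(A,R\otimes D)$ has width at most $n+(h-1)|t|+C$;
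\item[(b)] its dimension is at most $(n+|t|)^C$;
\item[(c)] $\EE^t(A,K_a\otimes D)=0$ for $t>C$.
\end{itemize}

We now bound the two terms of Proposition \ref{key} for $-1\leq j\leq n$. Put $Y=X^{>j}[j+1]$, so that the second term is $\dim\sigma^{-1}(L_a\otimes Y)$. By Lemma \ref{range}$(iii)$, statement (a) also holds for $Y$. Suppose that $(r,t)$ contributes to the bound in Lemma \ref{diag}. Then Lemma \ref{amp} gives
\begin{equation}\label{contract}
|t|-C\leq|r|\leq\frac{n+(h-1)|t|}{p}+C.
\end{equation}
Thus $|t|\leq\frac n{p-h+1}+C$, and (a) shows that $\EE^t(A,L_a\otimes Y)$ has width at most $n'$.

By Proposition \ref{nonzero}, we can apply Lemma \ref{model} to $Y$ over $\g\setminus\{0\}$ with $s$ small. By Lemma \ref{tate} and (b), the dimension of $\EE^t(A,L_a\otimes Y)$ is then small for these finitely many $t$, once $a\gg0$. So the second term is at most a small multiple of $g_h(n')$.

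For the first term, $\dim\sigma^j(K_a\otimes X)$, a contributing pair has $t\leq C$ by (c). Hence $r\geq j-t-C\geq|t|-C$. So \eqref{contract} holds again, the relevant modules have width at most $n'$, and their dimensions are bounded by (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The module $\Delta(w_\mu\cdot0)=\Xi X$ is built from the shifted tilting modules $\Xi X^i[-i]$, and
\[
\dim\Xi X^i=\sum_{\lambda,k}\dim\Hom(\Delta_\lambda\{k\},X^i)\,\dim\nabla(w_\lambda\cdot0).
\]
Apply Lemma \ref{hom} with $U=\g$, together with Propositions \ref{nonzero} and \ref{zero}. We find that $\|\Delta(w_\mu\cdot0)\|$ is at most a small multiple of $g_h(n')$.

By the translation principle \cite[II.7.11]{Ja}, every Weyl module $\Delta(\nu)$ is a summand of some $\Delta(w_\mu\cdot0)\otimes T$. Here $T$ is tilting of dimension at most $C$, and $\wid(w_\mu\cdot0)\leq\wid(\nu)+C$. If $\wid(\nu)\leq m$, we can take $n=m/p+C$ by \eqref{len}. Corollary \ref{weyl} now yields
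\[
g_h(m)\leq\exp\big(C(\log m)^{\lfloor h/2\rfloor+1}\big)\;g_h\Big(\frac m{p-h+1}+C\Big).
\]
As $p-h+1\geq2$, the argument of $g_h$ becomes bounded after $C\log m$ iterations. This proves the bound on $g_h$. Finally, $T(\lambda)$ occurs in $\Delta(\lambda)^\bullet$, so $\dim T(\lambda)\leq g_h(\wid\lambda)\dim\Delta(\lambda)$.
\end{proof}

\section{The lower bound}\label{s5}

In this section $h=3$ and $p>3$. The superpolynomial factor in Lemma \ref{coh} counts partitions into powers of $p$; such counts also govern higher extensions for $\mathrm{SL}_2$ \cite{EHP}. We show that they appear in the dimensions of tilting modules. Let $\beta(k,r)$ be the dimension of the weight space $H^{2k}(\mathbb G_a,\Bbbk)_{-r\alpha}$ in \eqref{Ga}.

\begin{prop}\label{embed}
Let $k\geq1$ and $r\geq2k$. There is a dominant weight $\nu$ with $\wid(\nu)\leq Cr$ and $\dim T(\nu)\geq\beta(k,r)$.
\end{prop}

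\begin{proof}
Let $x$ be the matrix unit in position $(1,3)$, let $\OO=Gx$, and let $B^+$ be the group of upper triangular matrices. Then $\overline\OO=\OO\cup\{0\}$, $F=\{\mathrm{diag}(a,b,a)\}$ and $\phi(z)=\mathrm{diag}(z,1,z^{-1})$. The projection $\bG_x\to B^+$ is a double cover. Put $m=2r-k$, let $\chi$ be the character $b^m$ of $F$, and put $\sS=\sS(\OO,\chi)$.

We first locate $\sS$. The subvariety $G\times^{B^+}\Bbbk x$ of $\tN$ maps onto $\overline\OO$, and this is an isomorphism over $\OO$. Let $Y\in\cD$ be the line bundle on it given by the character $(0,m,0)$ of $B^+$. It is obtained from a fixed object by applying the $m$th power of a fixed braid. So $Y\in\cW_{Cm}$ by Lemma \ref{range}. By Corollary \ref{supp}, the $Y^i$ are supported on $\overline\OO$. Away from $0$, the object $\pi_*Y$ is the line bundle $\chi$ on $\OO$, and it is built from the $\pi_*Y^i[-i]$. By Theorem \ref{AH}, some shift $\sS\{k'\}$ is therefore a summand of $\pi_*E_\lambda$ for some $\lambda$ with $l(\lambda)\leq Cm$. Put $\nu=w_\lambda\cdot0$.

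Let $M=\nabla(-k,k-r,k-r)=\Sym^{r-2k}(\Bbbk^3)\otimes\det^{k-r}$. The Weyl module $M^*$ is cyclic, so Theorem \ref{AR} gives
\[
\dim T(\nu)\geq\dim\Hom_G(M^{*[1]},T(\nu))\geq\dim\Hom(\cO_\cN\otimes M^*,\sS\{2k\}).
\]
The objects of $\cS_\cN$ supported at $0$ are sums of skyscrapers $T\{k''\}$ with $T$ tilting, and $H^{>0}(G,M\otimes T)=0$. So Lemma \ref{lift} applies to $\cO_\cN\otimes M^*$. It shows that the last Hom space surjects onto
\[
H^0(\bG_x,M\otimes\chi\{2k\})=H^{2k}\big(B^+,M\otimes(k,m,-k)\big).
\]
The highest weight of this coefficient module is $(0,r,-r)=r\alpha_2$. Every other weight has negative first coordinate. Such a weight is not a sum of positive roots, so it has no $B^+$-cohomology. The group therefore equals $H^{2k}(B^+,r\alpha_2)$. In the Lyndon--Hochschild--Serre spectral sequence, the root subgroups for $\alpha_1$ and $\alpha_1+\alpha_2$ cannot contribute to the weight $-r\alpha_2$. So this group has dimension $\beta(k,r)$.
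\end{proof}

\begin{cor}\label{lower}
As $n\to\infty$, there are dominant weights $\nu$ with $\wid(\nu)\leq n$ and $\dim T(\nu)\geq n^{(\frac12-o(1))\log_pn}$.
\end{cor}

\begin{proof}
There are $p^{s(s-1)/2}$ monomials $z_1^{c_1}\cdots z_s^{c_s}$ with $1\leq c_i\leq p^{s-i}$. For each of them, $k=\sum c_i$ and $r=\sum c_ip^i$ satisfy $2\leq2k\leq r\leq sp^s$. Hence some such pair has $\beta(k,r)\geq p^{s(s-1)/2}/(sp^s)^2$. Take $s$ maximal with $Csp^s\leq n$, so that $s=(1-o(1))\log_pn$.
\end{proof}

\section{Decomposition numbers in level one and in higher levels}\label{s6}

It remains to translate our results. Decomposition numbers are unchanged by extending $\Bbbk$. For partitions $\lambda,\mu$ of $n$ with at most $h<p$ columns, Ringel duality \cite{Do,Er} gives
\begin{equation}\label{ringel}
\sum_k[S(\lambda):D(\mu)\langle k\rangle]=(T(\mu^T):\nabla(\lambda^T)),
\end{equation}
where the right-hand side is computed for $\GL_h$ and $\lambda^T$ is the transpose partition. Every composition factor of $S(\lambda)$ is labelled by such a $\mu$.

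\begin{proof}[Proof of Theorem A]
By \eqref{ringel}, the left-hand side of \eqref{main} is at most $\sum_\mu\dim T(\mu^T)$. There are at most $(n+1)^h$ terms, and $\wid(\mu^T)\leq hn$. Apply Theorem \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\nu$ as in Corollary \ref{lower}. After twisting by a power of $\det$, we may assume that $\nu$ is a partition of $n-j$ with $j\in\{0,1,2\}$. Let $V=(\Bbbk^3)^{\otimes j}$. Since $p\neq3$, the module $T(\nu)$ is a summand of $T(\nu)\otimes V\otimes V^*$. So $T(\nu)\otimes V$ has an indecomposable summand $T(\mu^T)$ of dimension at least $\frac19\dim T(\nu)$, and $\mu$ is a partition of $n$. There are at most $n^C$ modules $\nabla(\lambda^T)$, each of dimension at most $n^C$. One of the multiplicities \eqref{ringel} is therefore at least $n^{-C}\dim T(\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
$(i)$ For $e=p$, the algebra $H_n(\kappa)$ is a quotient of the degenerate affine Hecke algebra \cite{BrK}. The formal character of $S(\lambda)$ is the sum of the residue sequences of the standard $\lambda$-tableaux. This is the shuffle product of the formal characters of the level one modules $S(\lambda^{(m)})$ of charge $\kappa_m$. By \cite[\S5.3]{Kl}, it follows that $S(\lambda)$ has the same composition factors as the module induced from their outer tensor product.

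The restriction of this induced module to $\mathfrak S_n$ is induced from a Young subgroup. By the Littlewood--Richardson rule its class is $\sum c_\nu[S(\nu)]$, where each $\nu$ has at most $h\ell$ columns. Each $c_\nu$ is a multiplicity in the $\GL_{h\ell}$-module $\bigotimes_m\nabla((\lambda^{(m)})^T)$, so $c_\nu\leq n^C$. Restriction does not decrease length. Now apply Theorem A with $h\ell$ in place of $h$.

$(ii)$ Take $e=p$ and $\kappa=(0,h,\dots,(\ell-1)h)$. This is admissible in the sense of \cite{BCH}, since $p>h\ell$. By \cite[Theorem A]{BCH}, the polynomial ${}^pn_{x,y}$ is the graded decomposition number of $H_{n'}(\kappa)$ labelled by the multipartitions $x\cdot0$ and $y\cdot0$, after a common number of full rows has been added to each. If $x\leq y$ and $y$ has length at most $n$, we can take $n'\leq Cn$. The result follows from $(i)$.
\end{proof}

\begin{eg}\label{paths}
Let $h\geq2$, $n=(m+1)p-1$ and $\mu=(1^n)$. The path $\mathsf t^\mu$ of \cite{BC} consists of $n$ steps in the direction $\varepsilon_1$. It meets a hyperplane orthogonal to $\varepsilon_1-\varepsilon_2$ after $p-1$ steps, and then after every $p$ steps. By reflecting in these hyperplanes alone, we can give each of the last $m$ segments of length $p$ either of the directions $\varepsilon_1,\varepsilon_2$. Exactly $\binom m{\lfloor m/2\rfloor}$ of the resulting paths are dominant. They have at most $m+1$ endpoints and at most $Cn$ different degrees. So for some $\lambda$ and $k$, the right-hand side of \eqref{BC} is at least $2^{n/p}/(Cn^3)$. By Theorem A, the sum of all entries of the decomposition matrix for $h$ columns is $\exp(O((\log n)^{\lfloor h/2\rfloor+2}))$.
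\end{eg}

\end{document}
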